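\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.85in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ks}{k_{\mathrm{sel}}}
\newcommand{\rc}{\mathrm{c}}
\newcommand{\rf}{\mathrm{f}}
\newcommand{\ro}{\mathrm{o}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\newtheorem{thm}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bfseries Invasion near the onset of pattern formation: linear determinacy, wavenumber selection, and Rayleigh--B\'enard convection}
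\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the spreading of localized disturbances slightly above a supercritical Turing instability, in a class of equations that includes reaction-diffusion systems and the two-dimensional Navier--Stokes--Boussinesq equations of thermal convection. We prove the marginal stability conjecture in this setting. For an open and dense set of small steep initial data, the solution converges to a single modulated front which travels at the linear spreading speed. Its position and phase carry explicit logarithmic corrections, and the pattern in its wake has the wavenumber predicted by Dee and Langer. For convection between rigid or stress-free plates we verify all hypotheses, at every Prandtl number. The proof eliminates the fast modes while retaining the exact linear dynamics of the leading edge. This reveals that differences of small solutions are dissipated in the critical exponential weight, although the equation has neither a comparison principle nor a monotone nonlinearity.
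\end{abstract}

\section{Introduction}

When a layer of fluid is heated from below just past the threshold of instability and then disturbed locally, convection rolls spread into the fluid at rest. Such fronts were measured by Fineberg and Steinberg \cite{FS}, following related experiments on Taylor vortices \cite{AC}; see \cite{MP} for recent simulations. The velocity $v$ and the rescaled deviation $\Theta$ from the conductive temperature profile solve
\begin{equation}\label{e:RB}
\begin{aligned}
v_t+v\cdot\nabla v+\nabla P&=\mathrm{Pr}\,\Delta v+\sqrt{\mathrm{Pr}\,\mathrm{Ra}}\;\Theta\,\mathbf e_z,\qquad \nabla\cdot v=0,\\
\Theta_t+v\cdot\nabla\Theta&=\Delta\Theta+\sqrt{\mathrm{Pr}\,\mathrm{Ra}}\;v_2,\qquad (x,z)\in\R\times(0,1).
\end{aligned}
\end{equation}
On both plates $\Theta=v_2=0$, and either $v_1=0$ (rigid plates) or $\partial_zv_1=0$ (stress-free plates). The net flux $\int_0^1v_1\,dz$ is zero. The same invasion process occurs in reaction-diffusion systems
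\begin{equation}\label{e:RD}
u_t=\mathsf D u_{xx}+f(u;\mu),\qquad u\in\R^n,\quad f(0;\mu)=0,
\end{equation}
near a Turing instability. In both cases a whole band of wavenumbers is available for the pattern. The \emph{marginal stability conjecture} of Dee and Langer \cite{DL} asserts that a localized disturbance selects one speed and one wavenumber, both determined by a double root of the linear dispersion relation. Logarithmic corrections to the position and phase were derived formally in \cite{ESvS}.

Pattern-forming fronts near onset were constructed in \cite{CE1,EW} for the Swift--Hohenberg equation and in \cite{HS} for the Taylor--Couette problem. Eckmann and Schneider \cite{ES1,ES2} proved stability of fronts that are faster than the linear spreading speed, against perturbations that preserve their tails. This excludes localized data. For such data, Collet and Eckmann \cite{CE2} obtained an upper bound on the speed in the Swift--Hohenberg equation. Selection without a comparison principle is known for pulled fronts with a constant wake \cite{AS,A2} and for pushed pattern-forming fronts in the FitzHugh--Nagumo system \cite{ACdR}. For pulled fronts in that system, stability is known \cite{ACdRS1,ACdRS2}. Selection near a Turing instability is listed as open in \cite{AHS}, and \cite[\S2.2]{ACdRS2} names even the spectral stability of the critical front as a remaining task. We know of no earlier selection theorem for \eqref{e:RB}, or for \eqref{e:RD} near a Turing instability.

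\paragraph{Summary of main results.} We prove the conjecture, including the logarithmic corrections, for generic small steep data near any nondegenerate supercritical Turing bifurcation (Theorem \ref{t:main}). We then show that \eqref{e:RB} undergoes such a bifurcation (Theorem \ref{t:RB}).

Our reduction parallels the one in Avery's proof of linear determinacy in a model of tumor growth \cite{A1}. There, fast variables are eliminated to produce a regular perturbation of a Fisher--KPP equation, and the leading edge is treated exactly, so that the speed equals the linear speed and is not merely close to it. Our slow variable is the complex amplitude of the pattern. The last step of \cite{A1} is an appeal to the selection theorem of \cite{A2}, which does not cover time-periodic fronts with a patterned wake. We rely instead on an energy estimate for the difference of two solutions.

\subsection{Rigorous results}

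Let $Y,Z$ be real Hilbert spaces, complexified when needed, and let $D=-i\partial_x$. For a function $f$ on $\R$ with values in $Y$ or $Z$, set $[f](x)=\|f\|_{H^1(x-1,x+1)}$. We write $\|\cdot\|$ for the norm of $L^2(\R)$, $\jb x=(1+x^2)^{1/2}$, and $\hat f(k)=\int e^{-ikx}f\,dx$. We consider equations in the integral form
\begin{equation}\label{e:eq}
u(t)=G(t,D)u_0+\int_0^t\Gamma(t-\tau,D)N(u(\tau))\,d\tau,\qquad u(t,x)\in Y,
\end{equation}
where $G,\Gamma,N$ depend on a parameter $\mu$ near $0$. For \eqref{e:RD} with $\mathsf D$ positive definite, take $Y=Z=\R^n$ and $G=\Gamma=\exp(t(f_u(0;\mu)-k^2\mathsf D))$. The first hypothesis is then automatic.

\begin{hyp}[Parabolic structure]\label{h:1}
The map $N:Y\to Z$ is smooth in $(u,\mu)$, with Taylor expansion $N_2(u,u)+N_3(u,u,u)+\dots$ in symmetric forms. The operators $G(t,k)\in\mathcal L(Y)$ and $\Gamma(t,k)\in\mathcal L(Z,Y)$ are defined for $t>0$ and $|\Im k|<\sigma_0$. They are continuous in $(t,k,\mu)$, smooth in $(k,\mu)$, holomorphic in $k$, and define real multipliers. They satisfy
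\[
G(t+\tau)=G(t)G(\tau),\qquad\Gamma(t+\tau)=G(t)\Gamma(\tau),\qquad \|G(t,k)\|+t^\nu\|\Gamma(t,k)\|\le C\quad(t\le1)
\]
for some $0\le\nu<1$, and $\|G(1,k)\|\le\frac12$ for $|\Re k|\ge C$. Finally, $G(t,D)$, $\Gamma(t,D)$ and $N$ commute with a reflection $f(x)\mapsto Sf(-x)$, where $S$ acts on $Y$ and on $Z$ as a bounded linear involution.
\end{hyp}

\begin{hyp}[Turing instability]\label{h:2}
There is $k_c>0$ such that, at $\mu=0$ and for real $k$, the spectrum of $G(1,k)$ lies in the open unit disk, except for an isolated, algebraically simple eigenvalue $1$ at $k=\pm k_c$. Write its continuation near $(k_c,0)$ as $G(t,k)e(k)=e^{\lambda(k)t}e(k)$. Then $\lambda$ is real for real $k$, and $\lambda=0$, $\partial_\mu\lambda>0$, $\partial_k^2\lambda<0$ at $(k_c,0)$.
\end{hyp}

Let $e^*(k)$ be the left eigenvector with $e^*e=1$; both are chosen holomorphic in $k$. The semigroup law gives $e^*\Gamma(t)=e^{\lambda t}e^\sharp$ for a functional $e^\sharp(k)$ on $Z$. At $\mu=0$, with $e=e(k_c)$ and $R_j=\int_0^\infty\Gamma(t,jk_c)\,dt$, the Landau coefficient is
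\begin{equation}\label{e:gamma}
\gamma=-e^\sharp(k_c)\big(2N_2(\bar e,R_2N_2(e,e))+4N_2(e,R_0N_2(e,\bar e))+3N_3(e,e,\bar e)\big).
\end{equation}
It is real by reflection symmetry.

\begin{hyp}[Supercriticality]\label{h:3}
$\gamma>0$.
\end{hyp}

After rescaling $x$, $\mu$ and $e$ we may assume $\partial_\mu\lambda=1$, $\partial_k^2\lambda=-2$ and $\gamma=1$. Put $\mu=\eps^2$. The \emph{linear spreading speed} $c>0$, the frequency $\omega>0$ and the complex wavenumber $k_*=k_r+i\eta$ are defined by
\begin{equation}\label{e:dr}
\lambda'(k_*)+ic=0,\qquad\lambda(k_*)+ick_*=i\omega;
\end{equation}
see Lemma \ref{l:speed}. The Dee--Langer wavenumber is $\ks=\omega/c$.

\begin{defi}[Critical front]
A \emph{critical front} is a solution $Q(x-ct,\omega t)$, defined for all $t\in\R$ and $2\pi$-periodic in its second argument, such that, uniformly in $\theta$,
\[
\lim_{\xi\to\infty}[Q(\cdot,\theta)](\xi)=0,\qquad\lim_{\xi\to-\infty}[Q(\cdot,\theta)-p(\cdot+\theta/\ks)](\xi)=0,
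\]
where $p$ is a steady solution with minimal period $2\pi/\ks$.
\end{defi}

\begin{defi}[Steep data]
Let $\mathcal X$ be the space of $u_0$ with $\|u_0\|_{\mathcal X}=\sup[u_0]+\|\jb x^3e^{\eta x}[u_0]\|<\infty$. We call $f\in\mathcal X$ a \emph{seed} if it has compact support and $e^*(k_*)\hat f(k_*)\ne0$.
\end{defi}

The space $\mathcal X$ contains every $u_0$ with $[u_0]$ bounded that vanishes for large positive $x$.

\begin{thm}[Selection near a Turing instability]\label{t:main}
Assume Hypotheses \ref{h:1}--\ref{h:3}. There are $\delta_0,\eps_0>0$ such that for $0<\eps<\eps_0$ all solutions with data in $\mathcal B=\{u_0\in\mathcal X:\sup[u_0]<\delta_0\}$ are global, and there exist a critical front $Q$ and a continuous map $\fa:\mathcal B\to\C$ with the following properties.
\begin{enumerate}
\item If $\fa=\fa(u_0)\neq0$, then for every $K>0$
\begin{equation}\label{e:conv}
\lim_{t\to\infty}\ \sup_{\xi\ge-K}\big[u(t,\sigma(t)+\cdot)-Q(\cdot,\theta(t))\big](\xi)=0,
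\end{equation}
where
\[
\sigma(t)=ct-\frac{3}{2\eta}\log t+\frac1\eta\log|\fa|,\qquad\theta(t)=\omega t+k_r(\sigma(t)-ct)+\arg\fa .
\]
\item The set $\mathcal U=\{\fa\ne0\}$ is open and dense in $\mathcal B$. More precisely, $\mathcal U\cap\mathcal X_0$ is dense in $\mathcal B\cap\mathcal X_0$ for every translation-invariant subspace $\mathcal X_0$ containing a seed, such as the compactly supported data.
\item If $f$ is a seed, then $\kappa f\in\mathcal U$ for all sufficiently small $\kappa>0$.
\end{enumerate}
\end{thm}

\begin{thm}[Selection in convection]\label{t:RB}
Fix $\mathrm{Pr}>0$ and either rigid or stress-free plates. Then \eqref{e:RB} satisfies Hypotheses \ref{h:1}--\ref{h:3} at the critical Rayleigh number $\mathrm{Ra}_c$, with $Y=L^2(0,1)^3$. Hence, for $\mathrm{Ra}-\mathrm{Ra}_c>0$ small, \eqref{e:conv} holds for an open and dense subset of the divergence-free, zero-flux data in $\mathcal B$.
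\end{thm}

\begin{remark}
The data need not be close to a front, and $\delta_0$ is independent of $\eps$, whereas the pattern has amplitude of order $\eps$. Some exceptional set is unavoidable, since $0\in\mathcal B$. We make no claim about data with $\fa=0$, or about the solution far behind the interface, where the data may create defects.
\end{remark}

\paragraph{Outline.} Section \ref{s:frame} reduces Theorem \ref{t:main} to three propositions. In Section \ref{s:red} we eliminate the fast modes, and in Section \ref{s:en} we prove the energy estimate. Sections \ref{s:edge}, \ref{s:conv} and \ref{s:wake} treat the leading edge, the interface and the wake. Section \ref{s:RB} proves Theorem \ref{t:RB}, and Section \ref{s:disc} discusses extensions.

\section{Front selection via marginal stability}\label{s:frame}

\paragraph{Linear spreading speed.} We first solve \eqref{e:dr}.

\begin{lemma}[Double root]\label{l:speed}
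For small $\eps$, \eqref{e:dr} has a locally unique solution with $c=2\eps+O(\eps^2)$, $\eta=\eps+O(\eps^2)$ and $k_r,\ks=k_c+O(\eps^2)$. For small $k$,
\begin{equation}\label{e:symbol}
\lambda(k_*+k)+ic(k_*+k)-i\omega=-k^2d(k),\qquad d(k)=1+O(|k|+\eps).
\end{equation}
\end{lemma}
\begin{proof}
Set $k_*=k_c+\eps K$ and $c=\eps C$. Since $\eps^{-2}\lambda=1-K^2+O(\eps)$, the equations at $\eps=0$ are $2K=iC$ and $\Re(1-K^2)=C\Im K$. They have the nondegenerate solution $(K,C)=(i,2)$, which persists. Then $\Im\lambda(k_*)=O(\eps^3)$, which gives the expansion of $\ks$. Taylor's formula gives \eqref{e:symbol}.
\end{proof}

Thus the critical modes are marginally stable in the weight $e^{\eta(x-ct)}$, and they diffuse with the complex coefficient $d_*=d(0)$.

\paragraph{Leading edge, interface and wake.} Global existence is Corollary \ref{c:global}. The number $\fa(u_0)$ will be defined in \eqref{e:adef} as the coefficient of a Gaussian tail in the leading edge.

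\begin{prop}[Generic tails]\label{p:A}
The map $\fa$ is continuous and has properties 2 and 3 of Theorem \ref{t:main}.
\end{prop}

\begin{prop}[Convergence at the interface]\label{p:B}
There is a nonzero solution $q=Q(x-ct,\omega t)$, $2\pi$-periodic in the second argument and with $[Q]\lesssim\jb\xi^4e^{-\eta\xi}$, such that \eqref{e:conv} holds for every $u_0\in\mathcal U$.
\end{prop}

\begin{prop}[Pattern in the wake]\label{p:C}
For small $\eps$, this solution is a critical front.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
Combine Corollary \ref{c:global} with Propositions \ref{p:A}--\ref{p:C}.
\end{proof}

\section{Elimination of the fast modes}\label{s:red}

We choose a small bandwidth $h$, then a small amplitude $\delta$, and finally $\eps_0$. In Sections \ref{s:red}, \ref{s:en} and \ref{s:wake}, constants implicit in $\lesssim$ may depend on $h$ but not on $\delta$ or $\eps$. Constants called $C_0$ are also independent of $h$.

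\subsection{Multipliers and mode filters}

\begin{lemma}\label{l:loc}
If an operator-valued symbol $m$ and its first $n\ge 2$ derivatives are bounded by $1$, then $[m(D)f]\le C_n\jb\cdot^{-n}*[f]$. If $m$ is bounded and holomorphic for $|\Im k|<\sigma_0$, the kernel may be replaced by $e^{-\sigma_0|x|/2}$, and $e^{sx}m(D)=m(D+is)e^{sx}$ for small $s$.
\end{lemma}
\begin{proof}
Use a partition of unity to split $f$ into pieces $f_j$ supported in $|x-j/2|\le1/2$. Plancherel's theorem gives $\|\jb{x-j/2}^nm(D)f_j\|_{H^1}\lesssim\|f_j\|_{H^1}$, and we sum over $j$. In the holomorphic case, shift the contour.
\end{proof}

Since $H^1$ is an algebra, \eqref{e:eq} is therefore locally well posed in the norm $\sup[u]$, and solutions are continuous in $t>0$ with values in $H^1_{\rm loc}$. Iterating \eqref{e:eq} shows that two bounded solutions satisfy $[u_1-u_2](t)\le C(t)e^{-\sigma_0|\cdot|/4}*[u_1-u_2](0)$. So the weighted norms below are finite on bounded time intervals whenever they are finite initially.

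We use Schneider's mode filters \cite{S1}, applied after conjugation with the exponential weight. Let $\chi(k)=\chi_0((k-k_c)/h)$, where $\chi_0$ is a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $s\in\{0,\eta\}$ and real $w$, define the amplitude, the critical part and the fast part by
\[
\mathcal A_sw=\chi(D)e^*(D+is)w,\qquad w^\rc=2\Re\big(e(D+is)\mathcal A_sw\big),\qquad w^\rf=w-w^\rc=:E_s(D)w.
\]
There is $\sigma_1=\sigma_1(h)>0$ such that, for real $k$ and each $j$,
\begin{equation}\label{e:fast}
\|\partial_k^j(E_s(k)G(t,k+is))\|+t^\nu\|\partial_k^j(E_s(k)\Gamma(t,k+is))\|\lesssim e^{-\sigma_1t}.
\end{equation}
Indeed, by Hypothesis \ref{h:2}, upper semicontinuity of the spectrum and the bound for large $k$, the spectral radius of $G(1,k)$ is uniformly below $1$ in a complex neighborhood of $\{k\in\R:||k|-k_c|\ge h/2\}$. The same is true near $\pm k_c$ on the complement of the critical eigenspace. Cauchy's estimates give the bounds on derivatives. Near $k=0$ and $k=\pm2k_c$, the decay of $G$ and $\Gamma$ is uniform in $h$.

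The fast modes depend on the past of the amplitude, and we use the following notation to record this. Let $f_1,\dots,f_n\ge0$ be functions of $\zeta=(t,x)$, extended by zero to $t<0$. We write $g=\cO(f_1,\dots,f_n)$ if $|g|$, or $[g]$ when $g$ is vector-valued, is bounded by
\[
\int\prod_jf_j(\zeta-\zeta_j)\,d\varpi(\zeta_1,\dots,\zeta_n),\qquad\text{where}\quad\int\Big(1+\sum_j|\zeta_j|\Big)^{20}d\varpi\lesssim1 .
\]
Here $\varpi$ is a positive measure on $([0,\infty)\times\R)^n$ that does not depend on the solutions. Such bounds can be multiplied and substituted into each other.

\subsection{The reduced equation for a difference of solutions}

Let $u_1,u_2$ be solutions on $[0,t_1]$ with $[u_j]\le\delta^3$. Set
\[
w=e^{s(x-ct)}(u_1-u_2),\qquad b=\mathcal A_sw,\qquad a_j=\mathcal A_0u_j,\qquad a_\pm=\tfrac12(a_1\pm a_2),
\]
and assume that $[w_0]=[w(0)]$ is bounded. Define
\[
\alpha_0=|a_1|+|a_2|,\qquad\alpha=\alpha_0+\delta\jb t^{-1}\lesssim\delta,\qquad\beta=|b|+\jb t^{-4}[w_0].
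\]

\begin{prop}[Reduction]\label{p:red}
We have $w=\cO(\beta)$ and $w^\rf=\cO(\alpha,\beta)+\cO(\jb t^{-4}[w_0])$. The amplitude solves $b_t=(\lambda(D+is)-sc)b+F$ with
\begin{gather}
F=\chi(D)(T_0+T_1)+\cO(\alpha,\alpha,\alpha,\beta)+s\,\cO(\alpha,\alpha,\beta),\label{e:F}\\
T_0=-\big(2|a_+|^2b+a_+^2\bar b+|a_-|^2b\big),\qquad|T_1|\le C_0h\,(\rho_h*\alpha_0)^2\,(\rho_h*|b|),\label{e:T}
\end{gather}
where $\rho_h(x)=h\jb{hx}^{-30}$. The term $T_1$ is a sum of trilinear Fourier multipliers in $(a_i,a_j,b)$, each with exactly one argument conjugated. Their symbols are smooth and compactly supported, uniformly in $\eps$, and are $O(\eps)$ when all wavenumbers are within $O(\eps)$ of $\pm k_c$.
\end{prop}

\begin{proof}
The function $w$ solves \eqref{e:eq} with $G,\Gamma$ replaced by $G_s=e^{-sct}G(t,D+is)$ and $\Gamma_s=e^{-sct}\Gamma(t,D+is)$, and with $N(u)$ replaced by
\[
\mathcal N=e^{s(x-ct)}(N(u_1)-N(u_2))=N_2(u_1+u_2,w)+\sum_{i\le j}N_3(u_i,u_j,w)+O\big(([u_1]+[u_2])^3[w]\big).
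\]
Applying $\mathcal A_s$ gives the equation for $b$, with
\begin{equation}\label{e:Fdef}
F=\chi(D)e^\sharp(D+is)\mathcal N.
\end{equation}

\emph{Step 1: rough bounds.} Let $\iota=e^{-\sigma_1t}\jb\cdot^{-30}*[w_0]$, and let $\mathcal K$ denote space-time convolution with $t^{-\nu}e^{-\sigma_1t}\jb x^{-30}$. By \eqref{e:fast} and Lemma \ref{l:loc},
\[
[w^\rf]\lesssim\iota+\mathcal K\big(([u_1]+[u_2])[w]\big).
\]
Hence $[w]\le\cO(\beta)+C\delta^3\mathcal K[w]$, and a Neumann series gives $w=\cO(\beta)$. The same argument applies to the pair $(u_j,0)$ with $s=0$, for which $\iota\lesssim\delta^3e^{-\sigma_1t}\lesssim\alpha^3$. We obtain
\[
u_j=\cO(\alpha),\qquad u_j^\rf=\cO(\alpha,\alpha),\qquad w^\rf=\cO(\alpha,\beta)+O(\iota),\qquad F=\cO(\alpha,\beta),
\]
and $\partial_ta_j-\lambda(D)a_j=\cO(\alpha,\alpha)$. Note also that $\delta^3\iota=\cO(\alpha,\alpha,\alpha,\beta)$. So any product of $\iota$ with $u_j$, $u_j^\rc$ or $u_j^\rf$ is an admissible remainder.

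\emph{Step 2: quadratic terms.} Products of two critical parts have Fourier support within $4h$ of $\{0,\pm2k_c\}$, where $E_s=I$ and $\chi=0$. For two critical modes with wavenumbers $k_1$ and $k_2+is$, eigenvalues $\lambda_1,\lambda_2$ and eigenvectors $e_1,e_2$, consider the symbol
\[
\int_0^\infty e^{-(\lambda_1+\lambda_2)\tau}\,\Gamma(\tau,k_1+k_2+is)\,d\tau\;N_2(e_1,e_2).
\]
It is smooth on a neighborhood of $(\pm k_c,\pm k_c)$ that does not depend on $h$. Summing over the four choices of signs defines a real-bilinear multiplier $\Phi_s(a,b)$ acting on amplitudes. The semigroup law gives
\[
\frac{d}{d\tau}\Big(G(t-\tau)\,e^{l\tau}\!\int_0^\infty e^{-l\tau'}\Gamma(\tau')\,d\tau'\Big)=\Gamma(t-\tau)e^{l\tau}
\]
at these wavenumbers, for small $l$. By Step 1, $\mathcal N=N_2(u_1^\rc+u_2^\rc,w^\rc)+\cO(\alpha,\alpha,\beta)$. Insert this in the integral equation for $w^\rf$ and integrate by parts in $\tau$. The nonlinear terms in the equations for $a_j$ and $b$ contribute $\cO(\alpha,\alpha,\beta)$, and the boundary term at $\tau=0$ is $O(\iota)$. Thus
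\[
w^\rf=\Phi_s(a_1+a_2,b)+\cO(\alpha,\alpha,\beta)+O(\iota),\qquad u_j^\rf=\Phi_0(a_j,a_j)+\cO(\alpha,\alpha,\alpha).
\]

\emph{Step 3: cubic terms.} Put $u_\pm^\rc=\frac12(u_1^\rc\pm u_2^\rc)$. Up to $\cO(\alpha,\alpha,\alpha,\beta)$ and a quadratic term annihilated by $\chi(D)$, $\mathcal N$ equals
\begin{multline}\label{e:cubic}
\big\{4N_2(u_+^\rc,\Phi_s(a_+,b))+2N_2(\Phi_0(a_+,a_+),w^\rc)+3N_3(u_+^\rc,u_+^\rc,w^\rc)\big\}\\
+\big\{2N_2(\Phi_0(a_-,a_-),w^\rc)+N_3(u_-^\rc,u_-^\rc,w^\rc)\big\}.
\end{multline}
Only terms with exactly one conjugated amplitude survive $\chi(D)$. Apply $e^\sharp(D+is)$ to these and freeze all symbols at the wavenumbers $\pm k_c$ and at $\eps=0$. Let $T_1$ be the error made in doing so. After inserting cutoffs at scale $h$, the $j$th derivatives of its symbols are $O(h^{1-j})$, uniformly in $h$ and $\eps\le h$. This gives the stated properties of $T_1$.

By \eqref{e:gamma}, the frozen version of $2N_2(u^\rc,\Phi_0(a,a))+N_3(u^\rc,u^\rc,u^\rc)$ is $-|a|^2a$. The first bracket in \eqref{e:cubic} freezes to the derivative of this map at $a_+$ in the direction $b$, which is $-2|a_+|^2b-a_+^2\bar b$. The second freezes to $\gamma_1|a_-|^2b+\gamma_2a_-^2\bar b$ with constants $\gamma_j$, and setting $b=a_-$ shows $\gamma_1+\gamma_2=-1$. The frozen terms therefore sum to
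\[
T_0+\gamma_2a_-(a_-\bar b-\bar a_-b).
\]

\emph{Step 4: alignment of phases.} It remains to show $a_-\bar b-\bar a_-b=s\,\cO(\alpha,\beta)$. Write $\mathcal A_s$ as convolution with a Schwartz kernel $K_s$. Since $K_s-K_0=O(s)$, we may replace $b$ by $K_0*w$. With $g(y)=K_0(x-y)(u_1-u_2)(y)$ and $W(y)=e^{s(y-ct)}$, we then have
\[
2(a_-\bar b-\bar a_-b)(x)=\iint g(y)\overline{g(y')}\,\big(W(y')-W(y)\big)\,dy\,dy'.
\]
The claim follows from $|W(y')-W(y)|\le s|y-y'|(W(y)+W(y'))$ and Step 1.
\end{proof}

\section{Dissipation in the critical weight}\label{s:en}

Weighted energy estimates were used in \cite{CE2,ESvS} to bound front speeds in equations whose nonlinearity has a sign. Proposition \ref{p:red} supplies a sign for general systems, and for differences of solutions:
\begin{equation}\label{e:sign}
\Re(\bar bT_0)\le-(|a_+|^2+|a_-|^2)|b|^2\le-\tfrac14\alpha_0^2|b|^2.
\end{equation}

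We remove the carrier wave from $b$ to obtain the \emph{envelope} $B(t,\xi)$. If $s=\eta$, put $\xi=x-ct$, $b=e^{i(\omega t+k_r\xi)}B$ and $\Lambda_0=0$. If $s=0$, put $\xi=x$, $b=e^{ik_mx}B$ and $\Lambda_0=\lambda(k_m)\in(0,2\eps^2)$, where $k_m=k_c+O(\eps^2)$ maximizes $\lambda$. We remove the same factor from $F,T_0,T_1$ without renaming them. By \eqref{e:symbol}, or by Taylor's formula at $k_m$,
\begin{equation}\label{e:B}
B_t=\Lambda_0B+\partial_\xi d(D)\partial_\xi B+F.
\end{equation}
Since $\hat B$ is supported in $|k|\le3h$, we may take $d-1\in C_c^\infty(\R)$ and $\Re d\ge\frac12$. The fact that $\Lambda_0$ is exactly zero for $s=\eta$ is the source of linear determinacy.

\begin{prop}[Energy estimate]\label{p:en}
Let $\phi(t,\xi)>0$ be $C^1$ and satisfy
\[
\phi(\zeta')\le(1+|\zeta-\zeta'|)^3\phi(\zeta),\qquad\phi_t\le\vartheta(t)\phi,\qquad\phi_\xi^2\le\vartheta(t)\phi^2,\qquad0\le\vartheta\le1.
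\]
If $h,\delta,\eps_0$ are small, then, uniformly in $t_1$ and $\phi$,
\begin{multline}\label{e:en}
\sup_{t\le t_1}\|\phi[w]\|^2+\int_0^{t_1}\Big(\|\phi B_\xi\|^2+\|\phi\alpha_0B\|^2+\|\phi F\|^2+\|\phi[w^\rf]\|^2\Big)dt\\
\lesssim\|\phi(0)[w_0]\|^2+\int_0^{t_1}(\vartheta+\Lambda_0)\|\phi B\|^2dt.
\end{multline}
\end{prop}

\begin{proof}
Let $\mathcal R$ be the right side of \eqref{e:en}, and let $\iint$ denote integration over $[0,t_1]\times\R$. Set
\[
\mathcal E=\sup_t\|\phi B\|^2,\qquad\mathcal D=\iint\phi^2(|B_\xi|^2+\alpha_0^2|B|^2),\qquad\mathcal S=\mathcal D+\delta^2\mathcal E+\mathcal R.
\]

\emph{Step 1: shifted products.} We claim that for $\zeta_1,\zeta_2\in[0,\infty)\times\R$,
\begin{equation}\label{e:shift}
\iint\phi^2\,\alpha(\cdot-\zeta_1)^2\,\beta(\cdot-\zeta_2)^2\lesssim(1+|\zeta_1|+|\zeta_2|)^8\Big(\mathcal S+\delta^2\iint\phi^2|F|^2\Big).
\end{equation}
Shifting $\phi^2$ costs six powers of $1+|\zeta_1|+|\zeta_2|$. The part $\jb t^{-4}[w_0]$ of $\beta$ then contributes $O(\mathcal R)$, and the product of $\delta\jb t^{-1}$ with $B$ contributes $O(\delta^2\mathcal E)$. The remaining product vanishes unless both shifted times are nonnegative. In that case
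\[
\alpha_0(\zeta-\zeta_1)|B(\zeta-\zeta_2)|\le(\alpha_0|B|)(\zeta-\zeta_1)+C\delta|\zeta_1-\zeta_2|\int_0^1|\nabla_{t,\xi}B|(\zeta-\tau\zeta_1-(1-\tau)\zeta_2)\,d\tau.
\]
By \eqref{e:B} and the bounded Fourier support, $\|\phi B_t\|\lesssim\Lambda_0\|\phi B\|+\|\phi B_\xi\|+\|\phi F\|$. This proves \eqref{e:shift}.

Since $F=\cO(\alpha,\beta)$ and $\delta$ is small, \eqref{e:shift} gives $\iint\phi^2|F|^2\lesssim\mathcal S$. By the Cauchy--Schwarz inequality, it follows that
\begin{equation}\label{e:rules}
\iint\phi^2\,\cO(\alpha,\beta)^2\lesssim\mathcal S,\qquad\iint\phi^2|B|\,\cO(\alpha,\alpha,\beta)\lesssim\mathcal S.
\end{equation}

\emph{Step 2: the energy balance.} Multiply \eqref{e:B} by $\phi^2\bar B$, take real parts and integrate. The commutator satisfies $\|\phi\,d(D)f-d(D)\phi f\|\lesssim\vartheta^{1/2}\|\phi f\|$, and $\|\phi B_\xi\|\lesssim\|\phi B\|$. So the diffusion term is at most $-\frac14\|\phi B_\xi\|^2+C\vartheta\|\phi B\|^2$.

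By \eqref{e:rules}, the two remainders in \eqref{e:F} contribute $O((\delta+\eps)\mathcal S)$. After removal of the carrier, $\chi=1$ near $k=0$. Hence $1-\chi(D)$ is the composition of $\partial_\xi$ with convolution by a bounded, rapidly decaying kernel. Moving this operator onto $\phi^2B$, we see that dropping $\chi(D)$ from \eqref{e:F} costs at most
\[
C\Big(\iint\phi^{-2}|\partial_\xi(\phi^2B)|^2\Big)^{1/2}\Big(\iint\phi^2|T_0+T_1|^2\Big)^{1/2}\lesssim\delta\mathcal S.
\]
The term $T_0$ is controlled by \eqref{e:sign}. For $T_1$ we need a constant independent of $h$. Comparing $\phi(\xi)B(\xi-y')$ with $\phi(\xi-y)B(\xi-y)$ at equal times gives
\[
\iint\phi^2\alpha_0(\cdot-y)^2|B(\cdot-y')|^2\le2\mathcal D+C\delta^2(1+|y|+|y'|)^8\mathcal S.
\]
Since $\int\rho_h$ does not depend on $h$, \eqref{e:T} yields $\iint\phi^2|B||T_1|\le C_0h\mathcal D+C\delta^2\mathcal S$. Altogether,
\[
\mathcal E+\mathcal D\le C\mathcal R+C_0h\mathcal D+C(\delta+\eps)\mathcal S.
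\]
Choose $h$ with $C_0h\le\frac12$, and then $\delta$ and $\eps_0$ small. Then $\mathcal E+\mathcal D\lesssim\mathcal R$. The other terms in \eqref{e:en} are bounded using Proposition \ref{p:red} and \eqref{e:rules}.
\end{proof}

The case $s=0$ gives global bounds of the type first proved by Schneider \cite{S2}.

\begin{corollary}[Global existence]\label{c:global}
There is $r_*$ such that if $r_*\le r\le1/\eps$ and $[u_0]\le1/r$, then the solution is global and $[u]\le Cr^{-1/2}\le\delta^3$.
\end{corollary}
\begin{proof}
Take $u_1=u$, $u_2=0$, $s=0$ and $\phi=(1+t/r^2)\jb{(x-x_0)/r}^{-2}$, so that $\vartheta=r^{-2}$ and $\alpha_0=|B|$. By Young's inequality, the last term of \eqref{e:en} is absorbed by $\iint\phi^2|B|^4$, at the price $Cr^{-4}\iint\phi^2$. As long as $[u]\le\delta^3$, the quantity $E(t)=\sup_{x_0}\|\jb{(\cdot-x_0)/r}^{-2}[u(t)]\|^2$ therefore satisfies
\[
E(t)\le C(1+t/r^2)^{-2}E(0)+C(1+t/r^2)/r.
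\]
Iterate over time steps $Kr^2$ with $C(1+K)^{-2}\le\frac12$. Since $E(0)\lesssim1/r$, we get $\sup[u]^2\lesssim E(t)\lesssim1/r$. For large $r$ this improves the assumed bound, and local existence continues the solution.
\end{proof}

We set $\delta_0=1/r_*$ and take $\eps_0\le\delta_0$.

\section{Asymptotics in the leading edge}\label{s:edge}

In this section and the next, $s=\eta$, and $\eps$ is fixed, so constants may depend on it. With $\phi=1$, \eqref{e:en} gives $\|[w(t)]\|\lesssim\|[w_0]\|$ for all $t$.

\subsection{An effective Dirichlet condition}

As in the Fisher--KPP equation \cite{NRR}, the leading edge behaves like a heat equation on a half-line.

\begin{lemma}\label{l:layer}
Suppose $\|e^{\eta\xi}[u_j(t)]\|\le M$ for $j=1,2$, with $M\ge1$. Then for all $\ell\ge1$ and $n\ge1$,
\[
\|\jb\xi^2F\|_{L^1}+\|B\|_{L^2(\xi<0)}\lesssim\ell^3\big(\|F\|_{L^2(-\ell,\ell)}+\|B_\xi\|_{L^2(-\ell,\ell)}\big)+C_nM^2\ell^{-n}.
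\]
\end{lemma}
\begin{proof}
We have $[u_j]\lesssim\min(1,Me^{-\eta\xi})$ and $[w]\lesssim\min(e^{\eta\xi},M)$, so $[\mathcal N]\lesssim M^2e^{-\eta|\xi|}$. The kernels in \eqref{e:Fdef} and in $\mathcal A_\eta$ are Schwartz functions. Hence $F$ on $\R$, and $B$ on $\xi<0$, are $O(M^2\jb\xi^{-n})$ for every $n$. On $(-\ell,\ell)$ use the Cauchy--Schwarz inequality for $F$, and integrate $B_\xi$ starting from $-\ell$.
\end{proof}

It therefore suffices to study $B^\ro(\xi)=B(\xi)-B(-\xi)$. Write $\partial_\xi(d(D)-d_*)\partial_\xi B=\partial_\xi^2m(D)B_\xi$ with $m\in C_c^\infty$, and let $\mathsf H_t=e^{td_*\partial_\xi^2}$. Then
\begin{equation}\label{e:odd}
B^\ro(t)=\mathsf H_{t-t_0}B^\ro(t_0)+\int_{t_0}^t\mathsf H_{t-\tau}\big(F+\partial_\xi^2m(D)B_\xi\big)^\ro(\tau)\,d\tau.
\end{equation}
Plancherel's theorem gives
\begin{equation}\label{e:heat}
\|\mathsf H_tf^\ro\|\lesssim t^{-3/4}\|\xi f\|_{L^1},\qquad\|\mathsf H_t\partial_\xi^2m(D)f\|\lesssim(1+t)^{-1}\|f\|.
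\end{equation}
We will also use \cite[Theorem 319]{HLP}: a kernel $K\ge0$ on $(0,\infty)^2$ that is homogeneous of degree $-1$ and satisfies $\int_0^\infty K(1,y)y^{-1/2}dy<\infty$ defines a bounded operator on $L^2(0,\infty)$.

\subsection{The Gaussian tail}

For a single solution, that is, for $u_1=u$ and $u_2=0$, define
\begin{equation}\label{e:adef}
\fm(u_0)=\int\xi B(0,\xi)\,d\xi+\int_0^\infty\!\!\int\xi F\,d\xi\,dt,\qquad\fa(u_0)=\frac{\fm(u_0)}{2\sqrt\pi\,d_*^{3/2}}.
\end{equation}
The functions $B$ and $F$ of a pair of solutions are the differences of those of its members.

\begin{lemma}\label{l:moment}
The integrals in \eqref{e:adef} converge for $u_0\in\mathcal B$. Suppose $u_j(0)\in\mathcal B$, $0<\kappa\le1\le L$, and
\[
\|e^{\eta x}[u_j(0)]\|\le M,\qquad\|[w_0]\|\le M\kappa,\qquad\|\xi B(0)\|_{L^1}\le M\kappa L.
\]
Then
\begin{equation}\label{e:moment}
\Big|\fm(u_1(0))-\fm(u_2(0))-\int\xi B(0,\xi)\,d\xi\Big|\le C_M\,\kappa^{0.96}L^{3/4}.
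\end{equation}
\end{lemma}
\begin{proof}
Set $g(t)=\|B_\xi\|+\|F\|+\|[w^\rf]\|+\kappa(1+t)^{-2}$ and $I_p=\|(1+t)^pg\|_{L^2(0,\infty)}$. Proposition \ref{p:en} with $\phi=(1+t)^p$ gives
\[
I_0\lesssim\kappa,\qquad I_p\lesssim\kappa+\|(1+t)^{p-1/2}B\|_{L^2_{t,\xi}}\quad(0<p\le0.7).
\]
Lemma \ref{l:layer} with $\ell^3=((1+t)/\kappa)^{0.01}$ and $n=600$ gives
\begin{equation}\label{e:Fg}
\|\jb\xi^2F\|_{L^1}+\|B\|_{L^2(\xi<0)}\lesssim\ell^3g.
\end{equation}
By \eqref{e:odd}, \eqref{e:heat} and the bounded support of $\hat B(0)$,
\[
\|B(t)\|\lesssim\kappa L(1+t)^{-3/4}+(\ell^3g)(t)+\int_0^t(t-\tau)^{-3/4}(\ell^3g)(\tau)\,d\tau.
\]
The kernel $t^{p-1/2}(t-\tau)^{-3/4}\tau^{1/4-p}1_{\tau<t}$ satisfies the condition of \cite{HLP} when $p<\frac34$. Using it in the variables $1+t$ and $1+\tau$, we find
\[
I_p\lesssim\kappa L+\kappa^{-0.01}I_{p-0.24}.
\]
Three applications give $I_{0.7}\lesssim\kappa^{0.97}L$. Finally,
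\[
\int_0^\infty\|\xi F\|_{L^1}dt\lesssim\kappa^{-0.01}I_{0.525}\le\kappa^{-0.01}I_0^{1/4}I_{0.7}^{3/4}\lesssim\kappa^{0.96}L^{3/4}.\qedhere
\]
\end{proof}

\begin{lemma}[Gaussian tail]\label{l:gauss}
Let $H(t,\xi)=\xi_+t^{-3/2}e^{-\xi^2/(4d_*t)}$, where $\xi_+=\max(\xi,0)$. For a single solution with data in $\mathcal B$ and for $T\ge1$,
\[
\int_T^{2T}\big(\|B-\fa H\|^2+\|[w^\rf]\|^2\big)\,dt\le C(u_0)\,T^{-3/4}.
\]
\end{lemma}
\begin{proof}
Use the preceding proof with $\kappa=L=1$, so that $I_{0.7}<\infty$. This and \eqref{e:Fg} take care of $w^\rf$, and of $B$ on $\xi<0$. On $\xi>0$ we have $B=B^\ro+B(-\cdot)$, and $\fa H^\ro$ has Fourier transform $-2ik\,\fm\,e^{-d_*k^2t}$. We compare this with \eqref{e:odd} for $t_0=0$.

By Young's inequality, the part $\tau\in[t/2,t]$ of the integral has norm $O(T^{0.26-0.7})$ in $L^2((T,2T)\times\R)$, which is sufficient. For $\tau\le t/2$,
\[
\Big|e^{-d_*k^2(t-\tau)}\widehat{F^\ro}(k)+2ik\,e^{-d_*k^2t}\!\int\xi F\Big|\lesssim|k|\,e^{-k^2t/4}(|k|+k^2\tau)\,\|\jb\xi^2F\|_{L^1}.
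\]
The norm of this in $L^2_k$ is $O(t^{-7/8}(1+\tau)^{1/8}\ell^3g)$, and $\int_0^\infty(1+\tau)^{1/8}\ell^3g\,d\tau\lesssim I_{0.7}$. The last bound also shows that omitting the times $\tau>t/2$ from $\fm$ changes $\fa H$ by $O(t^{-7/8})$ in $L^2$. The initial term is treated in the same way as $F$, and the term containing $m(D)$ contributes $O(t^{-1}\int g)$. All these errors are $O(t^{-7/8})$, as required.
\end{proof}

\subsection{Generic tails --- proof of Proposition \ref{p:A}}

Continuity of $\fa$ follows from \eqref{e:moment} with $L=1$ and $\kappa=\|u_1(0)-u_2(0)\|_{\mathcal X}$. Since $\|H(t)\|$ is a positive multiple of $t^{-3/4}$, Lemma \ref{l:gauss} determines $\fa$ uniquely. It follows that $\fa(u_0(\cdot-L))=e^{-ik_*L}\fa(u_0)$, so $\mathcal U$ is invariant under translations.

Let $f$ be a seed, with envelope $B_f$. Then $z:=\int B_f=e^*(k_*)\hat f(k_*)\ne0$. For $L\ge1$, the function $f_L=e^{-\eta L}f(\cdot-L)$ satisfies $\|e^{\eta x}[f_L]\|\lesssim1$ and $\|f_L\|_{\mathcal X}\lesssim L^3$. Its envelope is $e^{-ik_rL}B_f(\cdot-L)$, whose first moment has modulus $L|z|+O(1)$.

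Apply \eqref{e:moment} to the data $f_L$ and $0$, with $\kappa=1$. We get $|\fm(f_L)|\ge L|z|-CL^{3/4}>0$ for large $L$. By translation invariance $e^{-\eta L}f\in\mathcal U$, which is property 3.

If $\fm(u_0)=0$, apply \eqref{e:moment} to $u_0+L^{-4}f_L$ and $u_0$, with $\kappa=L^{-4}$. For large $L$,
\[
|\fm(u_0+L^{-4}f_L)|\ge|z|L^{-3}-CL^{-3.09}>0,
\]
while $L^{-4}f_L\to0$ in $\mathcal X$. This is property 2.\qed

\section{Convergence to the front}\label{s:conv}

\subsection{From the diffusive scale to the interface}

For $r\ge1$, let $\|f\|_r=r^{-3/2}\|\jb{\xi/r}^{-2}f\|$. This norm measures the slope of $f$ at scale $r$; in particular $\|\xi_+\|_r$ does not depend on $r$. We show that two solutions whose slopes are close at a large scale later have close slopes at small scales. The estimate is in the spirit of the large-scale boundary regularity of Avellaneda and Lin \cite{AL}.

\begin{prop}\label{p:local}
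Let $R$ be large, $R^{1/100}\le r_0\le R$ and $R^2/2\le t_1-t_0\le3R^2$. Let $u_1,u_2$ be solutions on $[t_0,t_1]$ with $[u_j]\le\delta^3$ and $\|e^{\eta\xi}[u_j]\|\le R^4$. Then
\[
\|[w(t_1)]\|_{r_0}\lesssim\sqrt{\log R}\,\big(\|[w(t_0)]\|_R+R^{-1}\big).
\]
\end{prop}
\begin{proof}
We first note that for odd $f$,
\begin{equation}\label{e:slope}
\|\mathsf H_tf\|_r\lesssim\|f\|_{r'}\qquad\text{if }r'^2\text{ is comparable to }r^2+t.
\end{equation}
Indeed, $\mathsf H_t$ is bounded in $\|\cdot\|_{r'}$. This settles the case $t\le r^2$. If $t>r^2$, it also handles the region $|\xi|\ge\sqrt t$, where $\jb{\xi/r}^{-2}\lesssim(r/r')^2\jb{\xi/r'}^{-2}$. On $|\xi|\le\sqrt t$ we have $|\partial_\xi\mathsf H_tf|\lesssim\|f\|_{r'}$, and hence $|\mathsf H_tf|\lesssim|\xi|\,\|f\|_{r'}$ by oddness. This proves \eqref{e:slope}. We also note that the second bound in \eqref{e:heat} holds in $\|\cdot\|_{r'}$ when $t\lesssim r'^2$, because the kernel decays rapidly at the scale $\sqrt{1+t}$.

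Now put $r(t)^2=r_0^2+t_1-t$ and $\phi=r^{-3/2}\jb{\xi/r}^{-2}$. This weight is admissible in Proposition \ref{p:en}, with $\vartheta=r^{-2}$. Set
\[
y=\|\phi B\|,\qquad g=\|\phi B_\xi\|+\|\phi F\|+R^{-2},\qquad y_0=\|[w(t_0)]\|_R+R^{-1}.
\]
The energy estimate, started at $t_0$, gives
\begin{equation}\label{e:loc1}
\|[w(t_1)]\|_{r_0}+\|g\|_{L^2_t}\lesssim y_0+\|y/r\|_{L^2_t}.
\end{equation}
Lemma \ref{l:layer}, with $\ell=r_0^{1/12}$ and a large fixed $n$, gives $r^{-3/2}(\|\xi F\|_{L^1}+\|B\|_{L^2(\xi<0)})\lesssim r_0^{1/4}g$. In \eqref{e:odd}, write $\mathsf H_{t-\tau}=\mathsf H_{(t-\tau)/2}^2$, and use \eqref{e:slope} for one factor and \eqref{e:heat} for the other. We obtain
\[
y(t)\lesssim y_0+r_0^{1/4}g(t)+r_0^{1/4}\int_{t_0}^t(t-\tau)^{-3/4}g(\tau)\,d\tau.
\]
With $\varsigma=r(t)^2$ and $\varsigma'=r(\tau)^2$,
\[
r(t)^{-1}(t-\tau)^{-3/4}\le r_0^{-1/2}\,\varsigma^{-1/4}(\varsigma'-\varsigma)^{-3/4},
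\]
and the last kernel satisfies the condition of \cite{HLP}. Hence $\|y/r\|_{L^2_t}\lesssim y_0\sqrt{\log R}+r_0^{-1/4}\|g\|_{L^2_t}$. For large $R$, the last term is absorbed in \eqref{e:loc1}.
\end{proof}

\subsection{The limit front --- proof of Proposition \ref{p:B}}

Let $u_0\in\mathcal U$. For large $n$, define $\tau_n$ by $\theta(\tau_n)=2\pi n$, so that $\tau_n\sim2\pi n/\omega$. Set
\[
u^n(t,x)=u(t+\tau_n,x+\sigma(\tau_n)),\qquad w_n=e^{\eta\xi}u^n .
\]
Then $\|[w_n]\|\lesssim n^{3/2}$. By the definitions of $\sigma$ and $\theta$, the envelope of $w_n$ is
\[
B_n(t,\xi)=\fa^{-1}\tau_n^{3/2}B(t+\tau_n,\xi+y_n),\qquad y_n=\sigma(\tau_n)-c\tau_n=O(\log n).
\]
Let $R=R_n=n^{11/24}$ and $n\le n'\le2n$. For $-2R^2\le t\le0$,
\[
\big|\tau_{n'}^{3/2}H(t+\tau_{n'},\xi+y_{n'})-\xi_+\big|\lesssim\log n+|\xi|\min\big(1,(R^2+\xi^2)/n\big).
\]
The right side has squared norm $\|\cdot\|_R^2\lesssim Rn^{-1/2}$. By Lemma \ref{l:gauss}, every interval $J\subset[-2R^2,0]$ of length at least $R^2/2$ therefore satisfies
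\begin{equation}\label{e:avg}
\frac1{|J|}\int_J\big(\|B_{n'}-\xi_+\|_R^2+\|[w_{n'}^\rf]\|_R^2\big)dt\lesssim Rn^{-1/2}+n^{9/4}R^{-5}\lesssim n^{-1/24}.
\end{equation}

Let $\tilde u$ be any solution with data in $\mathcal U$, possibly $u$ itself. By \eqref{e:avg}, there is $t_0\in[-2R^2,-R^2]$ with $\|[w_n-\tilde w_{n'}](t_0)\|_R\lesssim n^{-1/48}$. For $|t|\le R^2/2$ and $n^{1/200}\le r\le R$, Proposition \ref{p:local} bounds $\|[w_n-\tilde w_{n'}](t)\|_r$ by $Cn^{-1/50}$. Passing to smaller $r\ge1$ costs at most a factor $n^{3/400}$. Summing over dyadic values of $n$, we find a limit $w_\infty=e^{\eta\xi}q$, the same for all data in $\mathcal U$, with
\begin{equation}\label{e:cauchy}
\|[w_n-w_\infty](t)\|_r\lesssim n^{-1/80}\qquad(1\le r\le R_n,\ |t|\le R_n^2/2).
\end{equation}

Since $[u^n]\le\delta^3$, Lemma \ref{l:loc} lets us pass to the limit in \eqref{e:eq}, so $q$ is a solution for all $t\in\R$. It is nonzero by \eqref{e:cauchy} with $r=R$ and \eqref{e:avg} with $J=[-R^2/2,0]$. Since $\tau_{n+1}-\tau_n\to2\pi/\omega$ and $y_{n+1}-y_n\to0$, comparison of $u^{n+1}$ with $u^n$ gives $q(t+2\pi/\omega,x+2\pi c/\omega)=q(t,x)$. Thus $q=Q(x-ct,\omega t)$ with $Q$ periodic.

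For bounded $t$ and $|\xi|\le R_n$, \eqref{e:cauchy} gives $[w_\infty]\lesssim n^{3/2}\le R_n^4$. Hence $[w_\infty]\lesssim\jb\xi^4$. Likewise $[w_n]\lesssim\jb\xi^4$ uniformly in $n$, using \eqref{e:cauchy} for $|\xi|\le R_n$ and $\|[w_n]\|\lesssim n^{3/2}$ elsewhere. So $[u^n-q]\to0$ uniformly for $\xi\ge-K$ and bounded $t$. Finally, for $\tau_n\le t\le\tau_{n+1}$,
\[
\sigma(t)-\sigma(\tau_n)=c(t-\tau_n)+o(1),\qquad\theta(t)-2\pi n=\omega(t-\tau_n)+o(1),
\]
and \eqref{e:conv} follows from the continuity and decay of $Q$.\qed

\section{The pattern in the wake}\label{s:wake}

Constants are again independent of $\eps$. The solution $q$ does not depend on the datum, and $\mathcal U$ contains data with $[u_0]\le\eps$. Corollary \ref{c:global} with $r=1/\eps$ therefore gives $[q]\lesssim\eps^{1/2}$. For solutions defined for all times, we apply Proposition \ref{p:red} with $s=0$ and send the initial time to $-\infty$. It then holds with $\alpha=\alpha_0$ and $\beta=|b|$, where $b=a_1-a_2$ and $T_0=-(|a_1|^2a_1-|a_2|^2a_2)$.

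\begin{lemma}[Periodic patterns]\label{l:rolls}
There is a steady solution $p$ with minimal period $2\pi/\ks$ and amplitude $\mathcal A_0p=ze^{i\ks x}$, where $|z|=\eps(1+O(\eps))$.
\end{lemma}
\begin{proof}
This is the usual Lyapunov--Schmidt reduction. On $2\pi/\ks$-periodic functions, $E_0(D)$ is a projection. Write $p=2\Re(ze(\ks)e^{i\ks x})+p^\rf$. By \eqref{e:fast}, we can solve $p^\rf=\int_0^\infty E_0\Gamma(t,D)\,dt\,N(p)$ by contraction, and $p^\rf=O(|z|^2)$. Then $p$ is steady if and only if $\lambda(\ks)z+e^\sharp(\ks)N^{(1)}=0$, where $N^{(1)}$ is the first Fourier coefficient of $N(p)$. Translation and reflection symmetry give $e^\sharp N^{(1)}=-z|z|^2g(|z|)$ with $g$ real and continuous. By \eqref{e:gamma}, $g=1+O(|z|+\eps)$. Since $\lambda(\ks)=\eps^2+O(\eps^4)$, the intermediate value theorem provides $z$.
\end{proof}

Let $a=\mathcal A_0q$, and define
\[
A(T,X)=\eps^{-1}e^{-i\ks x}a(t,x),\qquad T=\eps^2t,\quad X=\eps(x-ct).
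\]
Because $c\ks=\omega$, the function $A$ is periodic in $T$, with period $2\pi\eps^2/\omega=O(\eps)$. This is how the Dee--Langer wavenumber enters.

\begin{lemma}[Fisher--KPP limit]\label{l:kpp}
The function $A$ is bounded uniformly in $\eps$. As $\eps\to0$, any sequence of translates of $A$ has a subsequence converging locally uniformly to a bounded solution of
\begin{equation}\label{e:kpp}
A''+2A'+A-|A|^2A=0.
\end{equation}
Up to a constant phase, every such solution is $0$, $1$, or a real front connecting $1$ at $-\infty$ to $0$ at $+\infty$.
\end{lemma}
\begin{proof}
Let $\tilde\eps=\max(\eps,\sup|a|)$, which tends to $0$, and define $\tilde A$ like $A$ with $\tilde\eps$ in place of $\eps$. It solves $\tilde A_T=\tilde\Lambda(D)\tilde A+\tilde F$, where $\tilde F$ is bounded and $\tilde\Lambda(K)=\tilde\eps^{-2}(\lambda(\ks+\tilde\eps K)+ic\tilde\eps K)$. On the band $|\tilde\eps K|\le4h$ we have $\Re\tilde\Lambda\le C-K^2/2$ and $|\partial_K^j\tilde\Lambda|\lesssim\jb K^{2-j}$. So the kernel of $\partial_Xe^{T\tilde\Lambda(D)}$, cut off to this band, is $O(T^{-1/2})$ in $L^1(\jb X^3dX)$ for $T\le1$. Duhamel's formula bounds $\tilde A_X$. Together with the equation, this gives equicontinuity in $(T,X)$.

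Pass to a convergent subsequence with $\eps/\tilde\eps\to\varrho$. In \eqref{e:F}, the rescaled filter tends to the identity and the rescaled remainder is $O(\tilde\eps)$. The rescaled $T_1$ tends to zero, because its kernels concentrate at scale $\tilde\eps$ and have integrals $O(\eps)$. The limit therefore solves
\[
\tilde A_T=\tilde A_{XX}+2\varrho\tilde A_X+\varrho^2\tilde A-|\tilde A|^2\tilde A\qquad\text{on }\R^2.
\]
The maximum principle for $|\tilde A|^2$ gives $|\tilde A|\le\varrho$. If $\tilde\eps/\eps$ were unbounded, we could arrange $\varrho=0$ and center at points where $|\tilde A|\ge\frac12$, a contradiction. Thus $A$ is bounded. The same argument now applies to $A$, with $\varrho=1$, and the limits are independent of $T$ because the period tends to zero.

For a solution of \eqref{e:kpp}, $e^{2X}\Im(\bar AA')$ is constant, and it vanishes if $A$ is bounded. So $A$ is real up to a constant phase. The energy $\frac12A'^2+\frac12A^2-\frac14A^4$ decreases strictly along nonconstant solutions, which gives the classification.
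\end{proof}

Let $\mathcal T_0=\{0\}$ and $\mathcal T_1=\{P\in\C:|P|=|z|/\eps\}$. These are the rescaled amplitudes of $0$ and of the translates of $p$. For $j=0,1$ put
\[
\Delta_j(X)=\min_{P\in\mathcal T_j}\ \sup_{T\in\R,\,|X'-X|\le1}|A(T,X')-P|,\qquad S_j(X)=\sup_{X'}\frac{\Delta_j(X')}{(1+|X-X'|)^2}.
\]
The following blow-up argument, of a kind familiar from geometric analysis, takes the place of an exponential dichotomy.

\begin{lemma}\label{l:three}
There is $\Delta_*\in(0,\frac14)$ such that, for small $\eps$, $\Delta_j(X)\le\Delta_*$ implies $\Delta_j(X)\le\frac12S_j(X)$.
\end{lemma}
\begin{proof}
Otherwise, after translation, there is a sequence $\eps\to0$ with $\Delta:=\Delta_j(0)\to0$ and $S_j(0)<2\Delta$. Let $P(X)$ be a minimizer in $\Delta_j(X)$. Then
\begin{equation}\label{e:chain}
|P(X+1)-P(X)|\le\Delta_j(X)+\Delta_j(X+1),
\end{equation}
so $V=(A-P(0))/\Delta$ satisfies $|V|\lesssim\jb X^3$. Apply Proposition \ref{p:red} to $q$ and the steady solution with amplitude $P(0)$. As in Lemma \ref{l:kpp}, a subsequence of $V$ converges locally uniformly to a polynomially bounded solution of the linearization of \eqref{e:kpp} at $\lim P(0)$.

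For $j=0$ this equation is $V''+2V'+V=0$, so $V=0$. For $j=1$, rotate so that $\lim P(0)=1$. The equation is $V''+2V'-2\Re V=0$, so $V$ is an imaginary constant, which is tangent to $\mathcal T_1$. In both cases $\Delta_j(0)=o(\Delta)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:C}]
If $\Delta_0\le\Delta_*$ everywhere, Lemma \ref{l:three} gives $\sup\Delta_0\le\frac12\sup\Delta_0$. Then $A=0$ and $q=\cO(|a|)=0$, which is false. Since $\Delta_0\to0$ at $+\infty$, there is a point $X_1$ with $\Delta_0(X_1)=\Delta_*$.

We claim that for small $\eps$, $\Delta_1\le\Delta_*$ on some half-line $(-\infty,X_0]$. Suppose this fails along a sequence $\eps\to0$. By Lemma \ref{l:kpp}, we may assume that $A(\cdot,X_1+\cdot)$ converges, and the limit must be a front. So there is $K$ such that $\Delta_1<\Delta_*$ on intervals $[X_1-K_\eps,X_1-K]$ with $K_\eps\to\infty$. Let $X_2$ be the largest point to the left of this interval with $\Delta_1(X_2)=\Delta_*$. A limit centered at $X_2$ is a bounded solution of \eqref{e:kpp} with $\Delta_1(0)=\Delta_*$ and $\Delta_1\le\Delta_*$ on $[0,\infty)$. By the classification there is no such solution, which proves the claim.

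For $X'\le X_0$, Lemma \ref{l:three} gives
\[
\frac{\Delta_1(X')}{(1+|X-X'|)^2}\le\frac{S_1(X')}{2(1+|X-X'|)^2}\le\frac12S_1(X).
\]
The supremum defining $S_1(X)$ may therefore be taken over $X'>X_0$. Hence $\Delta_1(X)\lesssim(1+X_0-X)^{-2}$ for $X\le X_0$. By \eqref{e:chain}, $A$ converges to a point of $\mathcal T_1$ as $X\to-\infty$, uniformly in $T$. Replace $p$ by the corresponding translate. Then $q-p=\cO(|a-\mathcal A_0p|)$ tends to zero as $x-ct\to-\infty$, so $q$ is a critical front.
\end{proof}

\section{Rayleigh--B\'enard convection --- proof of Theorem \ref{t:RB}}\label{s:RB}

The linear and weakly nonlinear theory of \eqref{e:RB} is classical \cite{Ch}. We verify the hypotheses in the form needed here. Put $u=(v,\Theta)$ and $\mathsf r=\sqrt{\mathrm{Pr}\,\mathrm{Ra}}$, and let $\mu=\mathsf r-\mathsf r_c$. In this section $\|\cdot\|$ is the norm of $L^2(0,1)$.

\paragraph{Parabolic structure.} Take $Y=L^2(0,1)^3$, $Z=(H^{2/3}(0,1)^*)^{3\times2}$, $N(u)=-u\otimes v$, and $S=\mathrm{diag}(-1,1,1)$ on $Y$ with the induced action on $Z$. The map $N$ is bounded and quadratic because $L^1\subset(H^{2/3})^*$.

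Let $\nabla_k=(ik,\partial_z)$. Write $v=(\psi',-ik\psi)$, with $\psi\in H^2_0$ for rigid plates and $\psi\in H^2\cap H^1_0$ for stress-free plates. The Stokes resolvent problem with spectral parameter $l$ and force $f$ reads
\[
l\int(\psi'\bar\phi'+k^2\psi\bar\phi)+\mathrm{Pr}\int(\psi''\bar\phi''+2k^2\psi'\bar\phi'+k^4\psi\bar\phi)=\int(f_1\bar\phi'+ikf_2\bar\phi)
\]
for all $\phi$ in the same space. By Poincar\'e's inequality, both quadratic forms differ from their values at $\Re k$ by a relative error $O(|\Im k|)$. For small $|\Im k|$ and $|\arg l|\le3\pi/4$, the Lax--Milgram lemma thus gives a solution, holomorphic in $k$, with
\[
(|l|+\jb{|k|}^2)\|v\|+\jb{|k|}\|\nabla_kv\|\lesssim\|f\|.
\]
The equation then shows that $\mathrm{Pr}\,\psi'''+f_1-lv_1$ has derivative $O(\jb{|k|}\|f\|)$ in $L^2$. Interpolation on intervals of length $\jb{|k|}^{-1}$ gives $\|\psi'''\|\lesssim\|f\|$, and so $\|\nabla_k^2v\|\lesssim\|f\|$. The same estimates hold for the temperature. They persist under the bounded buoyancy coupling when $|l|+|k|^2$ is large.

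Let $G(t,k)$ be the inverse Laplace transform of the resulting solution operator. The resolvent identity gives the semigroup law. The estimates give $\|G(1,k)\|\to0$ as $|\Re k|\to\infty$, and $\|\nabla_k^jG(t,k)\|\lesssim t^{-j/2}$ for $j\le2$ and $t\le1$. By interpolation, $\nabla_kG(t,k):L^2\to H^{2/3}$ has norm $O(t^{-5/6})$. Since $G(t,k)^*=G(t,\bar k)$, the operator $\Gamma(t,k)=G(t,k)\,\mathrm{div}_k:=-(\nabla_{\bar k}G(t,\bar k))^*$ satisfies Hypothesis \ref{h:1} with $\nu=5/6$.

\paragraph{Turing instability.} For real $k$, $G(t,k)$ is the composition of the orthogonal projection onto divergence-free, zero-flux fields with $e^{tL(k)}$, where $L(k)$ is self-adjoint with compact resolvent. At $k=0$ we have $v_2=0$, and $L(0)$ is negative definite. For $\kappa=k^2>0$, the quadratic form of $L(k)$ is $-\mathrm{Pr}\,I(v_2)/\kappa-J(\Theta)+2\mathsf r\Re\int v_2\bar\Theta$, where
\[
I(w)=\|w''\|^2+2\kappa\|w'\|^2+\kappa^2\|w\|^2,\qquad J(\Theta)=\|\Theta'\|^2+\kappa\|\Theta\|^2.
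\]
The largest eigenvalue therefore has the sign of $\mathrm{Ra}-\mathsf f(\kappa)/\kappa$, where $\mathsf f(\kappa)=\min I(w)J(\Theta)/(\int w\Theta)^2$.

\begin{lemma}[Neutral curve]\label{l:neutral}
The function $\mathsf f(\kappa)/\kappa$ attains its minimum $\mathrm{Ra}_c$ at a single point $k_c^2$, and this minimum is nondegenerate. The minimizers $w,\Theta$ there are unique up to scalar factors.
\end{lemma}
\begin{proof}
For stress-free plates $\mathsf f=(\pi^2+\kappa)^3$, and the claim is clear. For rigid plates it is usually read off a computed curve, so we give a proof. Put
\[
I_0=4\pi^4+2\pi^2\kappa+\kappa^2,\qquad J_0=\pi^2+\kappa,\qquad i_0=2J_0/I_0,\qquad j_0=1/J_0,
\]
and let a dot denote $\partial_\kappa$. On $H^2_0$, Wirtinger's inequality gives $\|w''\|^2\ge4\pi^2\|w'\|^2\ge4\pi^4\|w\|^2$. Hence
\[
I\ge I_0\|w\|^2,\qquad J\ge J_0\|\Theta\|^2,\qquad0\le\dot I\le i_0I,\qquad0\le\dot J\le j_0J.
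\]
The test functions $w=\sin^2\pi z$, $\Theta=\sin\pi z$ give $\mathsf f\le\frac{9\pi^2}{64}I_0J_0$. Thus
\begin{equation}\label{e:fbounds}
I_0J_0\le\mathsf f\le I_0J_0/\varrho,\qquad\varrho=0.72.
\end{equation}
So $\mathsf f/\kappa$ is below $20\pi^4$ at $\kappa=\pi^2$, exceeds $25\pi^4$ for $\kappa\ge3\pi^2$, and tends to infinity as $\kappa\to0$. We may therefore assume $\kappa\le3\pi^2$.

The number $\mathsf f^{-1/2}$ is the largest singular value of the pairing $\int w\Theta$ with respect to the forms $I$ and $J$. The problem splits into parts that are even and odd about $z=\frac12$. Enlarging $H^2_0$ to $H^2\cap H_0^1$ raises the singular values in each part to $(n^2\pi^2+\kappa)^{-3/2}$, with $n$ odd and $n$ even, respectively. By \eqref{e:fbounds},
\[
\frac{\mathsf f}{(4\pi^2+\kappa)^3}\le\frac{76}{343\varrho}<1,\qquad\frac{\mathsf f}{(9\pi^2+\kappa)^3}\le\frac{76}{1728\varrho}<\frac1{16}.
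\]
Hence the largest singular value is simple and belongs to the even part, where all the others are at least four times smaller. In particular $\mathsf f$ is smooth.

Normalize the minimizers by $I(w)=J(\Theta)=1$, and put $i=\dot I(w)$, $j=\dot J(\Theta)$. Expand $\log I+\log J-2\log\int w\Theta$ to second order in $\kappa$ and in even perturbations $w^\perp,\Theta^\perp$ that are $I$- and $J$-orthogonal to the minimizers. The part that is quadratic in the perturbations is
\[
I(w^\perp)+J(\Theta^\perp)-2\sqrt{\mathsf f}\int w^\perp\Theta^\perp\ge\tfrac34\big(I(w^\perp)+J(\Theta^\perp)\big).
\]
Minimizing over the perturbations gives
\[
\ddot{\mathsf f}/\mathsf f\ge2\|w\|^2+2ij-\tfrac83(V_I+V_J).
\]
Here $V_I$ is the squared norm of $\dot I(w,\cdot)$ on the $I$-orthogonal complement of $w$, and $V_J$ is defined likewise. From $0\le\dot I\le i_0I$ we get $V_I\le i(i_0-i)$, and similarly $V_J\le j(j_0-j)$.

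Since $\|w\|^2\|\Theta\|^2\ge1/\mathsf f$, \eqref{e:fbounds} yields $\|w\|^2\ge\varrho/I_0$ and $j\ge\varrho j_0$. Also $i\ge2J_0\|w\|^2\ge\varrho i_0$. With $y=I_0/J_0^2\in[1,4]$, we conclude that
\[
I_0\,\ddot{\mathsf f}/\mathsf f\ge2\varrho+4\varrho^2-\tfrac83\varrho(1-\varrho)(y+4/y)\ge3.51-2.69>0.
\]
Thus $\kappa\dot{\mathsf f}-\mathsf f$ has positive derivative on $(0,3\pi^2]$, which proves the lemma.
\end{proof}

At $(k_c,\mathsf r_c)$ the eigenvalue $0$ is therefore simple. Since the quadratic form vanishes on the eigenfunction, $\Re\int v_2\bar\Theta>0$, and hence $\partial_\mu\lambda>0$. Differentiating $\lambda=0$ twice along the neutral curve gives $\partial_k^2\lambda<0$. This is Hypothesis \ref{h:2}.

\paragraph{Supercriticality.} We use the classical energy argument. Work with $2\pi/k_c$-periodic, divergence-free, zero-flux fields and their $L^2$ inner product. Let $\mathcal Q$ be the symmetric bilinear form with $\mathcal Q(u,u)=-v\cdot\nabla u$, so that $\langle\mathcal Q(u,u),u\rangle=0$. Let $U_1=2\Re(e\,e^{ik_cx})$, and let $U_2$ be $-L^{-1}$ applied to the projection of $\mathcal Q(U_1,U_1)$. It contains only the wavenumbers $0$ and $\pm2k_c$. Differentiate the cubic identity at $U_1$ in the direction $U_2$. By \eqref{e:gamma} and self-adjointness,
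\[
\gamma\langle U_1,U_1\rangle=-2\langle\mathcal Q(U_1,U_2),U_1\rangle=\langle\mathcal Q(U_1,U_1),U_2\rangle=\langle-LU_2,U_2\rangle .
\]
For $U_1$, the horizontal mean of $v_2\Theta$ vanishes on the plates and has positive integral. Its $z$-derivative, which forces the mean temperature of $U_2$, is therefore nonzero. Hence $U_2\ne0$ and $\gamma>0$.

Finally, the critical eigenfunction has a nonzero temperature component, so for small $\eps$ there are seeds with $v=0$. Property 2 of Theorem \ref{t:main} thus applies to the subspace of divergence-free, zero-flux data.\qed

\section{Discussion}\label{s:disc}

We have shown that near a supercritical Turing bifurcation the linear dispersion relation fixes the speed, the logarithmic delay and the wavenumber of the invasion, exactly and not only to leading order in $\eps$. The data enter through the single complex number $\fa$. The proof requires no prior knowledge of the front and no stability theory for the pattern behind it, because the weight $e^{\eta\xi}$ suppresses the wake and the cubic term has a favorable sign there.

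Our result for convection is two-dimensional, so it says nothing about the orientation of rolls or about hexagons. We expect the hypotheses to hold for Taylor vortices, but have not verified them. Oscillatory instabilities are another natural direction. An inequality like \eqref{e:sign} persists for a complex Landau coefficient with $|\Im\gamma|<\sqrt3\,\Re\gamma$, but the analysis of the wake would have to change.

\end{document}
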